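\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\uw}{\underline{w}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Second order estimates for large $p$]{Second order Sobolev regularity of $p$-harmonic functions for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension, $p$-harmonic functions belong to $W^{2,2}_{\loc}$ for all sufficiently large $p$, and to $W^{2,2}$ up to the boundary when the domain and the data are $C^{1,1}$. More generally, given any $\gamma>-1$, we have $|Du|^\gamma Du\in W^{1,2}_{\loc}$ once $p$ is large. In place of the Cordes condition we use an estimate for the size of the critical set. The same estimate shows that the critical set of a nonconstant $\infty$-harmonic function has codimension at least two.
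\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\subset\Rn$ be a domain and $1<p<\infty$. A function $u\in W^{1,p}_{\loc}(\Om)$ is called $p$-harmonic if it is a weak solution of
\begin{equation*}
\Delta_pu:=\diverg(|Du|^{p-2}Du)=0.
\end{equation*}
Such functions have locally H\"older continuous gradients \cite{DiB,Lew,Tol}, and they are smooth outside the critical set $\{Du=0\}$. The existence of weak second derivatives is therefore a question about the behaviour of $u$ near this set.

In the plane, $u\in W^{2,2}_{\loc}$ for every $p$, see \cite{IM}. For $n\geq3$, Manfredi and Weitsman \cite{MW} obtained the same conclusion in the Cordes range
\begin{equation}\label{eq:Cordes}
1<p<3+\frac{2}{n-2},
\end{equation}
and Haarala and Sarsa \cite{HS} extended it up to the boundary. Improving on Dong, Peng, Zhang and Zhou \cite{DPZZ}, Sarsa \cite{Sa} proved that $|Du|^\gamma Du\in W^{1,2}_{\loc}$ if
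\begin{equation}\label{eq:Sarsa}
\gamma>-1+\frac{(n-2)(p-1)}{2(n-1)}.
\end{equation}
Kim \cite{Kim} recently went slightly past the endpoint of \eqref{eq:Cordes}. For the stress $|Du|^{p-2}Du$ there is a Sobolev theory for all $p$, due to Cianchi and Maz'ya \cite{CM} and to De Filippis, Kuusi and Mingione \cite{DKM}. None of these results decides whether the weak Hessian exists, even in $L^1_{\loc}$, when $p$ is large.

The right hand side of \eqref{eq:Sarsa} tends to $+\infty$ with $p$. The aim of this paper is to show that the true threshold tends to $-1$.

\begin{theorem}\label{thm:local}
Let $n\geq3$ and $\gamma>-1$. There is $p_0=p_0(n,\gamma)$ such that if $p\geq p_0$ and $u$ is $p$-harmonic in $\Om\subset\Rn$, then $|Du|^\gamma Du\in W^{1,2}_{\loc}(\Om;\Rn)$ and
\begin{equation*}
\int_{B_r}|D(|Du|^\gamma Du)|^2dx\leq Cr^{n-2}\sup_{B_{4r}}|Du|^{2+2\gamma}
\end{equation*}
whenever $B_{4r}\subset\subset\Om$, where $C=C(n,p,\gamma)$. In particular, $u\in W^{2,2}_{\loc}(\Om)$ for all $p\geq p_0(n,0)$.
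\end{theorem}

The value $\gamma=-1$ fails for every $p$, because $Du/|Du|$ has nonzero degree around a critical point of a planar solution. The counterpart of the main result of \cite{HS} is the following theorem. It asks more of the data than \cite{HS} does.

\begin{theorem}\label{thm:global}
Let $n\geq3$ and $p\geq p_0(n,0)$. Let $\Om\subset\Rn$ be a bounded $C^{1,1}$ domain and $\varphi\in C^{1,1}(\overline\Om)$. Then the $p$-harmonic function $u\in\varphi+W^{1,p}_0(\Om)$ belongs to $W^{2,2}(\Om)$.
\end{theorem}

Both theorems come from a bound for the critical set in the limit $p\to\infty$. Viscosity solutions of $\la D^2uDu,Du\ra=0$ are called $\infty$-harmonic. By \cite{OAI} they belong to $C^{1,\alpha}_{\loc}$ for some $\alpha=\alpha(n)>0$.

\begin{theorem}\label{thm:infinity}
The critical set of a nonconstant $\infty$-harmonic function in a domain of $\Rn$, $n\geq3$, has Hausdorff dimension at most $n-2$.
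\end{theorem}

Aronsson's function $|x_1|^{4/3}-|x_2|^{4/3}$ shows that this is sharp. We point out two limitations of Theorem \ref{thm:local}. The number $p_0$ is found by compactness and is not explicit. The exponents between \eqref{eq:Cordes} and $p_0$ are not treated.

Let us describe the proof. At the threshold \eqref{eq:Sarsa}, the fundamental solution makes $|Du|^{2\gamma}|D^2u|^2$ homogeneous of degree $-n$, and this is where the pointwise divergence inequalities stop working. We use maximum principles instead. Aronsson's planar $\infty$-harmonic functions \cite{Ar} of homogeneity $k=1+\beta$ satisfy, after normalization,
\begin{equation}\label{eq:model}
|Du|^{2/\beta}=\frac1\beta\Big(k|x|^2-\frac{k^2u^2}{|Du|^2}\Big)
=\frac1\beta\Big(k|x|^2-\frac{\la x,Du\ra^2}{|Du|^2}\Big).
\end{equation}
In Section \ref{sec:diff} we turn each of these two relations into a maximum principle for large $p$ in any dimension. Each principle breaks down somewhere, but they do so in different places. In Section \ref{sec:decay} we use them to show that $Du$ decays at critical points at a rate independent of $p$. In Section \ref{sec:three} we combine them into a three spheres inequality for $p=\infty$. Its equality case forces the critical points into the edges of a convex set, which gives codimension two in Section \ref{sec:size}. In Section \ref{sec:proof} we return to finite $p$ and sum the interior estimates over all scales.

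Comparing a gradient with that of a model solution is a classical idea, see for instance Kr\"oger \cite{Kr}. Distances adapted to the direction of the gradient also appear in the two-point argument of Lee and Oh \cite{LO}. The covering arguments follow Federer \cite{Fe}, Han, Hardt and Lin \cite{HHL}, and Cheeger, Naber and Valtorta \cite{CNV}. We rely on two recent preprints. A theorem of Ma, Wang and Zhu \cite{MWZ}, stated below as Theorem \ref{thm:MWZ}, is used once on the way to Theorem \ref{thm:local}. The result of \cite{OAI} is used only for Theorem \ref{thm:infinity}.

From now on $n\geq3$, $p\geq2$ and
$$\mu:=\frac1{p-1}.$$
The brackets $\la\cdot,\cdot\ra$ denote the inner product of vectors or of matrices, and $\cH^d$ is the $d$-dimensional Hausdorff measure.

\section{Differential inequalities}\label{sec:diff}

Let $u$ be $p$-harmonic. All computations in this section take place where $Du\neq0$. Put $v:=|Du|$, $\nu:=Du/v$ and $\ell:=\log v$, and write
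$$v^{-1}D^2u=a\,\nu\otimes\nu+\nu\otimes\kappa+\kappa\otimes\nu+S,\qquad \kappa\perp\nu,\quad S\nu=0.$$
Then $D\ell=a\nu+\kappa$ and $D\nu=S+\kappa\otimes\nu$. With $A:=\mu I+(1-\mu)\nu\otimes\nu$ the equation reads $\la A,D^2u\ra=0$, that is, $a=-\mu\tr S$. Define
$$Lf:=\la A,D^2f\ra+2\la D\ell,Df\ra,\qquad\Gamma(f,g):=\la ADf,Dg\ra,\qquad\Gamma(f):=\Gamma(f,f),$$
and $Q:=\sum_i\Gamma(\nu_i)=|\kappa|^2+\mu|S|^2$. Since $a^2\leq n\mu^2|S|^2$,
\begin{equation}\label{eq:Gamma}
\Gamma(\ell)=a^2+\mu|\kappa|^2\leq n\mu Q.
\end{equation}
Differentiating the equation gives $L(u_{x_i})=2\Gamma(\ell,u_{x_i})$. We insert $Du=e^\ell\nu$ and use $\la\nu,L\nu\ra=-Q$ to find
\begin{equation}\label{eq:L1}
L\ell=Q+\Gamma(\ell),\qquad L\nu=-Q\nu,\qquad Lu=2av.
\end{equation}
Decompose $x=s\nu+z$ with $z\perp\nu$. As $Lx=2D\ell$ and $\sum_i\Gamma(x_i,\nu_i)=-a$, we have
\begin{equation}\label{eq:L2}
\begin{gathered}
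Ds=(1+\la z,\kappa\ra)\nu+Sz,\qquad Ls=-Qs,\\
\tfrac12L|x|^2=1+(n-1)\mu+2as+2\la z,\kappa\ra.
\end{gathered}
\end{equation}

The first lemma is a standard Bernstein estimate, compare \cite{ES}.

\begin{lemma}\label{lem:Lip}
If $u$ is $p$-harmonic in $B_{2r}$, then $\sup_{B_r}|Du|\leq C(n)r^{-1}\sup_{B_{2r}}|u|$.
\end{lemma}

\begin{proof}
Let $r=1$ and let $\phi\in C_0^\infty(B_2)$ equal $1$ on $B_1$. The operator $L_0:=L-2\Gamma(\ell,\cdot)$ has drift $2(1-\mu)\kappa$. It satisfies $L_0(u^2)=2v^2$ and $L_0(v^2)=2v^2(Q+\Gamma(\ell))$. By Young's inequality, $L_0(\phi^2v^2)\geq-Cv^2$ with $C=C(n)$. Hence $\phi^2v^2+Cu^2$ attains its maximum over the support of $\phi$ at a point where $\phi v=0$.
\end{proof}

Given $\beta>0$, we set $k:=1+\beta$ and
\begin{gather*}
E:=\frac\ell\beta,\qquad\tau:=e^E,\qquad\sigma:=\frac{ku}{\tau^k},\qquad\tilde s:=\frac{ku}v=\sigma\tau,\\
\tilde N:=\frac{k|x|^2-\tilde s^2}{\beta},\qquad G:=\frac{\tilde N}{\tau^2}-1,\qquad N_b:=|x|^2+\frac{|z|^2}b\quad(b>0).
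\end{gather*}
Note that $N_\beta=(k|x|^2-s^2)/\beta$, so \eqref{eq:model} says $\tau^2=\tilde N=N_\beta$. By the \emph{dilation} of $u$ by $R$ we mean $R^{-k}u(R\,\cdot)$. It preserves $\sigma$ and $G$, and it divides $\tau^2$, $\tilde N$ and $N_b$ by $R^2$. The errors in the next two lemmas depend on $p$ and $\beta$ only through $\mu/\beta$. This will matter in Section \ref{sec:decay}.

\begin{lemma}\label{lem:G}
Let $0<\beta\leq M$ and $\delta>0$. Suppose that $G-h(\sigma,E)$ has a local minimum, equal to zero, at a point where $|\sigma|\leq1$, where $h$ and its first and second derivatives are bounded by $1$, and where
$$d:=1-\sigma^2+h+\tfrac12h_E-\tfrac k2\sigma h_\sigma\geq\delta.$$
There is $C=C(n,M,\delta)$ such that if $\mu/\beta\leq1/C$, then at this point
\begin{equation}\label{eq:G}
kd\,h_{\sigma\sigma}+k\sigma h_\sigma+h_E\leq C\mu/\beta.
\end{equation}
\end{lemma}

\begin{proof}
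After a dilation, $v=\tau=1$ at the point. The function $\frac12|x|^2-F(u,\ell)$ has a local minimum zero there, where
$$F:=\frac k2u^2e^{-2\ell}+\frac\beta{2k}e^{2\ell/\beta}\big(1+h(\sigma,E)\big).$$
At the point,
$$F_u=\sigma+\tfrac\beta2h_\sigma,\quad F_{uu}=k+\tfrac{k\beta}2h_{\sigma\sigma},\quad F_\ell=d/k,\quad|F_{u\ell}|\leq C,\quad|F_{\ell\ell}|\leq C/\beta.$$
The first order conditions are $s=F_u+F_\ell a$ and $z=F_\ell\kappa$. Since $|x|^2=2F$, they give
\begin{equation}\label{eq:z}
|z|^2\leq2F-F_u^2+C|a|\leq\frac\beta k\Big(d-\frac12h_E-\frac k2\sigma h_\sigma\Big)+C|a|.
\end{equation}
In particular $\Gamma(\ell)\leq a^2+C\mu(\beta+|a|)$. By \eqref{eq:L1} and \eqref{eq:L2}, the second order condition yields
$$0\leq1-F_{uu}+\frac{|z|^2}{F_\ell}-\mu F_\ell|S|^2+C\Big(\mu+|a|+\frac{\Gamma(\ell)}\beta\Big).$$
We insert \eqref{eq:z} and $\mu|S|^2\geq a^2/(n\mu)$ to get
$$\frac\beta{2d}\big(kd\,h_{\sigma\sigma}+k\sigma h_\sigma+h_E\big)\leq-\frac{\delta a^2}{kn\mu}+C\Big(\mu+|a|+\frac{a^2}\beta\Big).$$
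If $\mu/\beta$ is small, the right hand side is at most $C\mu$.
\end{proof}

\begin{lemma}\label{lem:N}
Let $0<\beta\leq M$, let $\eps>0$ be small depending on $n$ and $M$, and let $\mu/\beta$ be small depending on $n$, $M$ and $\eps$. Put $b:=(1+\eps)\beta$. Suppose that
$$\Phi:=E-\chi(E)-\frac{1-\vartheta}2\log N_b-\frac\vartheta2\log\tilde N$$
has a local maximum at a point $x\neq0$ where $|\chi'(E)|\leq\eps/4$ and $|\chi''(E)|\leq1$.
\begin{itemize}
\item[(i)] If $\vartheta=0$, so that the last term is absent, then $s^2\leq\eps N_b$ at this point.
\item[(ii)] If $\vartheta=\eps^2$, then $\tilde N\leq(1+\eps)N_\beta$ at this point.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the conclusion fails. We may assume that $N_b=1$ and $s\geq0$ at the point. Write
$$\eta:=\mu/\beta,\qquad Y:=Q/\beta,\qquad m:=\la z,\kappa\ra/b-1.$$
The constants $C$ below depend only on $n$ and $M$. By \eqref{eq:Gamma} and $|z|^2\leq b$,
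\begin{equation}\label{eq:Y}
\Gamma(E)\leq n\eta Y,\qquad|a|/\beta\leq\sqrt{n\eta Y},\qquad(1+m)^2\leq Y.
\end{equation}
From \eqref{eq:L2} and $N_b=(1+1/b)|x|^2-s^2/b$ we obtain $\frac12\partial_\nu N_b=-sm$ and
$$\tfrac12LN_b\leq1+2\la z,\kappa\ra-\frac{\la z,\kappa\ra^2}b+\frac{Qs^2}b+C\Big(\eta+\frac{|a|}\beta\Big).$$
Here $s^2=1-(1+1/b)|z|^2$ and $Q|z|^2\geq\la z,\kappa\ra^2$. Therefore
$$\tfrac12LN_b\leq\frac Y{1+\eps}-\mathcal R+C\big(\eta+\sqrt{\eta Y}\big),\qquad\mathcal R:=2(1+b)m+(1+2b)m^2.$$

In case (ii) we have $\tilde N\geq1$ and $s^2-\tilde s^2=\beta(\tilde N-N_\beta)\geq\beta\eps\tilde N/2$. Thus $|\tilde s|<s\leq1$ and $s-\tilde s\geq\beta\eps\tilde N/4$. By \eqref{eq:L1}, $D\tilde s=k\nu-\tilde sD\ell$ and $L\tilde s=-Q\tilde s$. It follows that
\begin{equation}\label{eq:Ntilde}
\tfrac12\partial_\nu\log\tilde N=\frac{k(s-\tilde s)+\tilde s^2a}{\beta\tilde N}\geq\frac\eps4-\frac{|a|}\beta
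\end{equation}
and, since $\Gamma(\tilde s)\geq k^2-2k|a|$, that $L\tilde N\leq C(1+Y)$.

In both cases the inequality $L\Phi\leq0$ now gives, for small $\eps$ and $\eta$,
\begin{equation}\label{eq:second}
\frac\eps8Y+(1-\vartheta)\mathcal R\leq C\eps^2.
\end{equation}
As $\mathcal R\geq-C$, we have $Y\leq C/\eps$ and hence $|a|/\beta\leq C\sqrt{\eta/\eps}$. The condition $\partial_\nu\Phi=0$ reads
$$(1-\vartheta)sm=\frac\vartheta2\partial_\nu\log\tilde N-(1-\chi')\frac a\beta.$$
In case (i) we use $s^2>\eps$, and in case (ii) we use \eqref{eq:Ntilde}, to conclude that $m\geq-\eps^2$ if $\eta$ is small. Then $\mathcal R\geq-C\eps^2$, and $Y\geq1/2$ by \eqref{eq:Y}. This contradicts \eqref{eq:second}.
\end{proof}

\section{Decay at critical points}\label{sec:decay}

In this section we prove the following estimate.

\begin{proposition}\label{prop:decay}
There are $\beta_0\in(0,1)$, $p_1$ and $C$, depending only on $n$, such that if $p\geq p_1$, $u$ is $p$-harmonic in $B_1$, $u(0)=0$ and $Du(0)=0$, then
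$$|u(x)|\leq C|x|^{1+\beta_0}\sup_{B_1}|u|\quad\text{for all }x\in B_1.$$
\end{proposition}

The proof starts from an exponent that is large compared with $1/p$.

\begin{theorem}[{\cite[Corollary 8.2]{MWZ}}]\label{thm:MWZ}
Let $n\geq3$ and $B>0$. If $p$ is large enough depending on $n$ and $B$, then every bounded $p$-harmonic function in $B_1$ satisfies
$$[Du]_{C^{0,B/(p-1)}(B_{1/2})}\leq C(n,p,B)\sup_{B_1}|u|.$$
\end{theorem}

We first show that the bound $k|u|\leq|x|^k$ almost implies $\tau^2\leq N_\beta$.

\begin{lemma}\label{lem:gradient}
For each $\delta>0$ there is $\eta=\eta(n,\delta)>0$ with the following property. Let $0<\beta\leq1$, $\mu\leq\eta\beta$ and $R\geq R(n,\beta,\delta)$. If $u$ is $p$-harmonic and $k|u|\leq|x|^k$ in $B_{2R}$, then
\begin{equation}\label{eq:gradient}
E\leq\tfrac12\log N_\beta+\delta\big(1+|E|+\log\max\{1,\tilde N\}\big)\quad\text{in }B_R\cap\{Du\neq0\}.
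\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq:gradient} for small $\delta$, with $C\delta$ in place of $\delta$. Let $\eps:=\delta/12$ and $\chi(E):=\frac\eps4\sqrt{1+E^2}$. For $c\geq\delta$ define
$$\tau_c:=e^{E-\chi(E)-c},\qquad\sigma_c:=\tilde s/\tau_c,\qquad G_c:=\tilde N/\tau_c^2-1.$$
By Lemma \ref{lem:Lip}, $\tau\leq C(n,\beta)|x|$ in $\overline B_R$. Hence $\tau_c<|x|/2$ near the origin, on $\partial B_R$ if $R$ is large, and everywhere if $c$ is large. Moreover,
\begin{equation}\label{eq:sigma-c}
|x|^k\geq k|u|=|\sigma_c|\tau_cv\geq|\sigma_c|\tau_c^ke^{\beta\delta}.
\end{equation}

\underline{Step 1}: We show that $G_\delta>0$ wherever $|\sigma_\delta|\leq1$. Consider the set of pairs $(c,x)\in[\delta,\infty)\times\overline B_R$ with $|\sigma_c|\leq1$ and $G_c\leq\eps\sigma_c^2$. On this set $\tau_c\geq|x|/2$, so it is compact and stays away from $x=0$ and $\partial B_R$. By \eqref{eq:sigma-c}, $|x|^2\geq\sigma_c^2\tau_c^2(1+2\beta\delta/k)$ there. This gives $G_c\geq(1+2\delta)\sigma_c^2-1$, and so $\sigma_c^2\leq1/(1+\delta)$.

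Suppose that the set is nonempty, and take a pair with the largest $c$. Then $G_c-\eps\sigma_c^2$ has a local minimum zero at $x$. Multiplying $u$ by a positive constant changes $\tau$ by a constant factor and leaves $\tilde s$ and $\tilde N$ unchanged. We do this, keeping the function $\tau_c$ fixed, so that $\tau=\tau_c$ at $x$. Now $G-h$ has a local minimum zero at $x$, where
$$h:=\eps\sigma^2+\tau_c^2/\tau^2-1,\qquad|h_E|\leq\eps/2.$$
In Lemma \ref{lem:G} we have $d\geq1-\sigma^2-3\eps\geq\delta/4$. The left hand side of \eqref{eq:G} is $2k\eps(d+\sigma^2)+h_E\geq\eps$. This is impossible for small $\eta$.

\underline{Step 2}: Where $\tau_\delta\leq|x|$, the inequality \eqref{eq:gradient} is clear. On the compact set $K:=\{\tau_\delta\geq|x|\}\subset B_R\setminus\{0\}$ we have $|\sigma_\delta|\leq1$ by \eqref{eq:sigma-c}. Thus $\tilde N\geq\tau_\delta^2$ on $K$ by Step 1. With $b=(1+\eps)\beta$, the function
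$$\Phi:=\log\tau_\delta-\frac{1-\eps^2}2\log N_b-\frac{\eps^2}2\log\tilde N$$
is nonpositive on $\partial K$. At an interior maximum, Lemma \ref{lem:N}(ii) gives $\tau_\delta^2\leq\tilde N\leq(1+\eps)^2N_b$. Hence $\Phi\leq\eps$ on $K$. Since $N_b\leq N_\beta$, this implies \eqref{eq:gradient}.
\end{proof}

\begin{lemma}\label{lem:no-peak}
There is $\beta_0=\beta_0(n)\in(0,1)$ such that each $\beta\in(0,\beta_0]$ admits a radius $R=R(n,\beta)>1$ with the following property. If $\mu\leq\beta_0\beta$ and $u$ is $p$-harmonic with $k|u|\leq|x|^k$ in $B_R$, then $k|u|<1$ on $\partial B_1$.
\end{lemma}

\begin{proof}
Suppose not. We shall find several rays on which $k|u|$ nearly equals $|x|^k$, and see that their directions are incompatible.

\underline{Step 1}: Admissible sequences. Call a sequence of $p_j$-harmonic functions $u_j$ \emph{admissible} if $\beta_j\to0$, $\mu_j/\beta_j\to0$, and, on balls exhausting $\Rn$, we have $k_j|u_j|\leq|x|^{k_j}$ and \eqref{eq:gradient} holds with $\delta_j\to0$. By Lemma \ref{lem:gradient} there is an admissible sequence with $k_ju_j=1$ somewhere on $\partial B_1$. We often omit the index of $\beta_j$ and $k_j$.

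A sequence of unit vectors $\mathbf e_j$ is a \emph{positive ray} if
$$u_j(r\mathbf e_j)=r^k/k+o(\beta)\quad\text{locally uniformly for }r\in(0,\infty).$$
A \emph{negative ray} is a positive ray of the admissible sequence $-u_j(-x)$. Admissibility and rays are preserved by subsequences and by a fixed dilation. Consequently, given any factors $R_i>0$, the dilations of $u_{j(i)}$ by $R_i$ are admissible and keep any finitely many given rays, provided that $j(i)$ grows fast enough. We call such a sequence a \emph{refinement}.

\underline{Step 2}: A Hamilton--Jacobi inequality. For $(y,t)\in\R^{n-1}\times\R$ put
$$w_j(y,t):=\frac{u_j(\sqrt\beta\,y,t)-t}\beta,\qquad T(y,t):=t\log|t|-t+\frac{|y|^2}{2t},$$
and write $\nabla$ for the gradient in $y$. At $x=(\sqrt\beta\,y,t)$ with $t\neq0$ we have $\operatorname{sgn}(t)|x|^k/k=t+\beta T+O(\beta^2)$. In particular $w_j\leq T+o(1)$ for $t>0$. Let
$$H(y,t,\xi):=\tfrac12|\xi|^2-\tfrac12\log(t^2+|y-t\xi|^2),\qquad H^*(y,t,\zeta):=\max_\xi\big(\la\zeta,\xi\ra-H(y,t,\xi)\big).$$
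The function $H$ is convex in $\xi$, because the Hessian of $\frac12\log(1+|\xi|^2)$ is at most $I$. We claim that
\begin{equation}\label{eq:HJ}
\partial_tw_j+\la\zeta,\nabla w_j\ra\leq H^*(y,t,\zeta)+o(1),
\end{equation}
uniformly as long as $(y,t)$ stays in a compact subset of $\Rn\setminus\{0\}$ and $\zeta$ and $w_j(y,t)$ stay bounded.

It suffices to consider points at which the left hand side is bounded below. Write $\xi=\nabla w_j$. Since $Du_j=(\sqrt\beta\,\xi,1+\beta\partial_tw_j)$,
\begin{equation}\label{eq:HJ-aux}
\tfrac14|\xi|^2-C\leq\partial_tw_j+\tfrac12|\xi|^2\leq\frac{e^{2\beta E}-1}{2\beta}.
\end{equation}
So $E\geq-C$. Next, $|z|\leq\sqrt\beta(|y|+|t||\xi|/v)$ gives $N_\beta\leq C(1+|\xi|^2)$, and $u_j=t+O(\beta)$ gives $\tilde N\leq C(1+|E|)$. By \eqref{eq:gradient}, $E\leq C+2\log(1+|\xi|)$. For $\beta\leq1/4$ the last term of \eqref{eq:HJ-aux} is at most $2e^{E/2}\leq C(1+|\xi|)$. Hence $\xi$, $E$ and $\partial_tw_j$ are bounded. Then $N_\beta=t^2+|y-t\xi|^2+o(1)$, and \eqref{eq:gradient} and \eqref{eq:HJ-aux} give $\partial_tw_j+H(y,t,\xi)\leq o(1)$. This proves \eqref{eq:HJ}.

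We use \eqref{eq:HJ} in the following form.
\begin{itemize}
\item[($*$)] Let $(y(t),t)$, $t_0\leq t\leq t_1$, be a piecewise $C^1$ curve avoiding the origin, and let $f'\geq H^*(y,t,y')$. If $w_j\geq f-o(1)$ at $t_1$, then $w_j\geq f-o(1)$ along the curve.
\end{itemize}
Indeed, one integrates \eqref{eq:HJ} over the part of the curve where $-1\leq w_j-f\leq0$. The conclusion is uniform when the curves stay in a compact set avoiding the origin and $y'$ and $f$ are bounded.

On the positive $t$-axis we have $H^*(0,t,0)=\log t=\partial_tT(0,t)$. So if $|x_j|\to r_0>0$ and $u_j(x_j)=|x_j|^k/k+o(\beta)$, a rotation and ($*$) show that the same holds locally uniformly on the segment from $0$ to $x_j$. Dilating by factors tending to zero, we see that $x_j/|x_j|$ is a positive ray of a refinement. In particular, there is an admissible sequence with a positive ray.

\underline{Step 3}: A lower bound. In Steps 3--5 we consider any admissible sequence with a positive ray, rotated so that the ray is the $t$-axis. Let $\uw(y,t)$ be the lower limit of $w_j(y',t')$ as $j\to\infty$ and $(y',t')\to(y,t)$. The set $\Sigma:=\{|y|+\pi t>0\}$ is parametrized by
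$$t=\varrho\cos\theta,\qquad|y|=\varrho(\sin\theta-\theta\cos\theta),\qquad\varrho>0,\quad0\leq\theta<\pi,$$
with Jacobian $\varrho\sin^2\theta$. On $\Sigma$ define
$$W:=-\theta|y|+t\big(\log\varrho-\tfrac12\theta^2-1\big).$$
Then $W$ is $C^1$, it is smooth where $y\neq0$, and
\begin{equation}\label{eq:W}
\nabla W=-\theta\frac y{|y|},\qquad\partial_tW=\log\varrho-\tfrac12\theta^2,\qquad T-W=t\big(\log|\cos\theta|+\tfrac12\tan^2\theta\big).
\end{equation}
Since $|y-t\nabla W|=\varrho\sin\theta$, we have $\partial_tW+H(y,t,\nabla W)=0$.

Consider a curve on which $y/|y|$ and $\varrho\sin\theta$ are constant. It satisfies $y'=D_\xi H(y,t,\nabla W)$, so by convexity $dW/dt=H^*(y,t,y')$ along it. Also $|y|=O(t^{-2})$ as $t\to\infty$. Follow this curve up to a large time $t_1$, and then go straight to $(0,t_1+1)$, where $w_j\to W$. On the last piece both $dW/dt-\log t$ and $H^*-\log t$ tend to zero as $t_1\to\infty$. Applying ($*$) and letting $t_1\to\infty$, we obtain
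\begin{equation}\label{eq:lower}
\uw\geq W\quad\text{in }\Sigma.
\end{equation}

The equation for $u_j$ is $(1-\mu)\la D^2u_jDu_j,Du_j\ra+\mu|Du_j|^2\Delta u_j=0$. Divide it by $\beta$ and recall that $\mu/\beta\to0$. By the usual stability argument, $\uw$ is a viscosity supersolution in $\Sigma$ of
$$\mathcal Ew:=w_{tt}+2\la\nabla w,\nabla w_t\ra+\la\nabla^2w\nabla w,\nabla w\ra=0.$$
The integral curves of $X:=\partial_t+\la\nabla W,\nabla\ra$ are those on which $y/|y|$ and $\varrho$ are constant. Hence $\mathcal EW=X(\log\varrho)=0$ where $y\neq0$.

\underline{Step 4}: Contact in every half-space. Let $\omega\in\R^{n-1}$ be a unit vector. We claim that there is no $c_0>0$ such that every point with $|y|=t>0$ satisfies
\begin{equation}\label{eq:dichotomy}
\uw-W\geq c_0t\quad\text{or}\quad\la y/t,\omega\ra\leq-c_0.
\end{equation}
Suppose that there is. For $\eps\geq0$ define the even function $g_\eps$ by $g_\eps(0)=0$ and
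$$(1+\eps)g_\eps'(r)-\arctan g_\eps'(r)=r.$$
By \eqref{eq:W}, $W=T-tg_0(|y|/t)$ for $t>0$. For $\eps>0$ the function
$$V:=T-tg_\eps(|y/t-\lambda\omega|)$$
is smooth in $\{t>0\}$, and
$$t\,\mathcal EV=1+(g_\eps')^2(1-g_\eps'')\geq\frac\eps{1+\eps}.$$
For $\eps=0$ and $|y|=t$ we have $V-W=t\big(\lambda g_0'(1)\la y/t,\omega\ra+O(\lambda^2)\big)$. By \eqref{eq:lower} and \eqref{eq:dichotomy} we can therefore fix small positive $\lambda$, $\eps$ and $c$ so that $V+ct\leq\uw$ on $\{|y|=t\}$.

In the cone $\{|y|\leq t\}$ we have $V+ct-\uw\leq Ct$, while $V=T\geq\uw$ at $(\lambda\omega,1)$. So for $0<\varsigma<1$ the function $V+ct-\frac c2t^{1+\varsigma}-\uw$ attains a positive maximum at an interior point of the cone, and $\frac c2t^\varsigma\leq C$ there. The supersolution property gives $\eps/(1+\eps)\leq2C\varsigma$. This is false for small $\varsigma$, which proves the claim.

In the limit, dilation by $R$ acts by $w\mapsto R^{-1}w(R\,\cdot)-t\log R$, and this leaves $W$ invariant. Thus the claim yields a refinement for which $\uw=W$ at a point $(y_0,1)$ with $|y_0|=1$ and $\la y_0,\omega\ra\geq0$.

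\underline{Step 5}: A negative ray. Let $K:=\{\uw=W\}$, a relatively closed subset of $\Sigma\cap\{y\neq0\}$. Suppose that a smooth function $\psi$, restricted to $K$, has a strict local maximum zero at some point. Then $\uw-W-\eps e^{\Lambda\psi}$ has local minima converging to this point as $\eps\to0$. At these minima
$$0\geq\mathcal E(W+\eps e^{\Lambda\psi})=\eps\big(\Lambda^2(X\psi)^2+O(\Lambda)+o(1)\big).$$
As $\Lambda$ is arbitrary, $X\psi=0$ at the point. So $X$ is orthogonal to the normal of every ball touching $K$ from outside. By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, a closed set with this property contains each integral curve of $X$ that it meets.

We follow the integral curve through $(y_0,1)$ as $\theta\to\pi$. By \eqref{eq:W} and lower semicontinuity, $\uw\leq T$ at its endpoint $(\pi\varrho y_0,-\varrho)$. Along a subsequence we get points $x_j$ with $|x_j|\to\varrho$,
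$$u_j(x_j)=-|x_j|^k/k+o(\beta)\quad\text{and}\quad-x_j/|x_j|=(-\pi\sqrt\beta\,y_0,1)+o(\sqrt\beta).$$
By Step 2, $-x_j/|x_j|$ is a negative ray of a refinement. Undoing the rotation and changing the sign of $\omega$, we have proved the following. Given a positive ray $\mathbf e_j$ and unit vectors $\omega_j\perp\mathbf e_j$, some refinement has a negative ray $\mathbf f_j$ with
\begin{equation}\label{eq:new-ray}
|\mathbf f_j-\mathbf e_j|=(\pi+o(1))\sqrt\beta,\qquad\la\mathbf f_j-\mathbf e_j,\omega_j\ra\geq-o(\sqrt\beta).
\end{equation}
By symmetry the same holds with positive and negative interchanged.

\underline{Step 6}: Conclusion. Say that a ray has slope $q\in\R^{n-1}$ if it equals $(\sqrt\beta\,q,1)+o(\sqrt\beta)$. Start from a positive ray of slope $0$ and apply \eqref{eq:new-ray} three times. We obtain a negative, a positive and a negative ray, with slopes $q_1$, $q_2$ and $q_3$ such that
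$$|q_1|=|q_{i+1}-q_i|=\pi\quad\text{and}\quad\la q_{i+1}-q_i,q_i\ra\geq0\quad\text{for }i=1,2.$$
Thus $|q_3|^2\geq3\pi^2$, and the point $(-q_3,-1)$ lies in $\Sigma$. There $\uw\leq T$ because the last ray is negative, and $T<W$ by \eqref{eq:W}. This contradicts \eqref{eq:lower} for the first ray.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $\beta_0$ be as in Lemma \ref{lem:no-peak}. Fix $p$ so large that $\mu\leq\beta_0^2$ and Theorem \ref{thm:MWZ} applies with $B=1/\beta_0$. Let $\omega(r)$ be the supremum of $\sup_{B_r}|u|$ over all $u$ as in the statement with $|u|\leq1$. Let $\beta$ be the supremum of the exponents $\beta'$ with $\omega(r)=O(r^{1+\beta'})$. Then $\beta\geq\mu/\beta_0$.

Suppose that $\beta\leq\beta_0$. Since $\omega(rr')\leq\omega(r)\omega(r')$, we have $\omega(r)\geq r^k$ for all $r<1$. Given small $\eps$ and $r$, choose $u$ with $\max_{\partial B_r}|u|\geq r^k/2$. The function
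$$|u(x)|\,|x|^{-k}e^{-\eps|\log(|x|/r)|}$$
tends to zero at the origin, so it attains its maximum over $0<|x|\leq1/2$ at some $x_r$. The maximum is at least $1/2$, and hence $x_r\to0$ as $r\to0$. The functions $u(|x_r|x)/|u(x_r)|$ are bounded in modulus by $|x|^ke^{\eps|\log|x||}$, with equality somewhere on $\partial B_1$. Letting $r\to0$ and then $\eps\to0$, we get an entire $p$-harmonic function that contradicts Lemma \ref{lem:no-peak}.

Thus $\beta>\beta_0$. For $u$ as in the statement, $|u(x)|/|x|^{1+\beta_0}$ therefore attains its maximum over $0<|x|\leq1/2$. If this maximum is positive, then by Lemma \ref{lem:no-peak} it is attained where $|x|\geq1/(2R(n,\beta_0))$. The estimate follows.
\end{proof}

\section{A three spheres inequality}\label{sec:three}

Let $p_j\to\infty$, and let $u_j$ be locally uniformly bounded $p_j$-harmonic functions on sets exhausting an open set $U$. By Lemma \ref{lem:Lip}, along a subsequence $u_j\to u$ locally uniformly and the graphs $\{(x,u_j(x),Du_j(x))\}$ converge in the Kuratowski sense to a relatively closed set $J\subset U\times\R\times\Rn$. We call $J$ a \emph{limit solution} and its elements $(x,u(x),\xi)$ \emph{jets}. The quantities of Section \ref{sec:diff} are evaluated at jets with $\xi$ in place of $Du$.

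Limit solutions are preserved by translations, by rescalings and, through a diagonal argument, by locally bounded Kuratowski limits. The function $u$ obeys the maximum principle, and the jets obey the bound of Lemma \ref{lem:Lip}. We also use the following observation. Suppose that a continuous function on an open set $O$ has a nonempty compact set of maximizers in $J\cap O$. Then its restrictions to the graphs of $(u_j,Du_j)$ have local maxima that accumulate at one of these maximizers.

Fix $\beta>0$. For a jet with $x\neq0$ consider the conditions
\begin{itemize}
\item[(I)] $k|u|\leq|x|^k$;
\item[(II)] $G\geq0$, if $\xi\neq0$ and $|\sigma|\leq1$;
\item[(III)] $\tau^2\leq N_\beta$, if $\xi\neq0$.
\end{itemize}
For $|x|=1$, conditions (I) and (II) together say that $|u|\leq1/k$ and $|\xi|\leq\Psi_\beta(u)$. Here the graph of $\Psi_\beta$ is parametrized by $\tau^2=k/(\beta+\sigma^2)$ and $ku=\sigma\tau^k$, $|\sigma|\leq1$. The function $\Psi_\beta$ is even, continuous, decreasing in $|u|$ and at least $1$. Condition (III) implies
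\begin{equation}\label{eq:radial}
\tau^2\leq\frac k\beta|x|^2\quad\text{and}\quad|\la\xi,x\ra|\leq|x|^k,
\end{equation}
the latter because $(1-t)(1+t/\beta)^\beta\leq1$ for $t=|z|^2/|x|^2$.

Let $\cP_\beta(x,u,\xi)$ be the infimum of those $\lambda>0$ for which $(x,u/\lambda,\xi/\lambda)$ satisfies (I)--(III). By the above description, $\cP_\beta$ is continuous in all its variables, including $\beta$. It is positive when $(u,\xi)\neq0$, and $\cP_\beta<1$ exactly when (I)--(III) hold strictly. Moreover, $\cP_\beta(x,u,\xi)=|x|^{-\beta}\cP_\beta(x/|x|,u/|x|,\xi)$ and
$$k|u||x|^{-k}\leq\cP_\beta(x,u,\xi)\leq\max\{k|u||x|^{-k},|\xi||x|^{-\beta}\}.$$
For $\overline B_r(y)\subset U$ define
\begin{gather*}
P_\beta(y,r):=\max\{\cP_\beta(x-y,u(x)-u(y),\xi):(x,u(x),\xi)\in J,\ |x-y|=r\},\\
m(y,r):=\max_{\overline B_r(y)}|u-u(y)|.
\end{gather*}
If $\overline B_{2r}(y)\subset U$, then
\begin{equation}\label{eq:P-m}
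m(y,r)\leq k^{-1}r^kP_\beta(y,r)\leq C(n)\,m(y,2r).
\end{equation}

\begin{lemma}\label{lem:contact}
Let $J$ be a limit solution. Assume that either $U=\Rn$ and $\cP_\beta\leq1$ at all jets with $x\neq0$, or that $\cP_\beta\leq1$ over a closed annulus in $U$ centred at the origin and $\cP_\beta<1$ over its boundary. In the second case, only jets over the annulus are considered.
\begin{itemize}
\item[(a)] If equality holds in \textup{(III)} at a jet with $E=E_0$, then there is a jet with $\sigma=0$, $G=0$ and $|E-E_0|\leq8$.
\item[(b)] If $G=0$ at a jet with $E=E_0$ and $0\leq\pm\sigma\leq1$, then $\pm ku(x)=|x|^k$ for some $x$ with $|\log|x|-E_0|\leq8$.
\item[(c)] If $\pm ku(x)=|x|^k$, then the same is true at every point $tx$, $0<t<1$, of the region considered. Over each such point there is a jet with equality in \textup{(III)}.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $b=(1+\eps)\beta$ and maximize
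$$\Phi:=E-\tfrac\eps{64}(E-E_0)^2-\tfrac12\log N_b$$
over the jets with $|E-E_0|\leq8$. Since $N_b\leq N_\beta\leq(1+\eps)N_b$, the maximum is nonnegative. At maximizers we have $|E-E_0|<8$ and $e^{-\eps}N_\beta\leq\tau^2\leq N_\beta$. For small $\eps$ they therefore lie over a fixed compact subset of the interior of the region. By Lemma \ref{lem:N}(i), applied to $u_j$, one of them satisfies $s^2\leq\eps N_b$. Letting $\eps\to0$, we get a jet with $\tau^2=k|x|^2/\beta$. By (I) it has $|\sigma|\leq1$, and then (II) forces $\sigma=G=0$.

(b) We may take the plus sign and assume that $\sigma=\sigma_0<1$ at the given jet. Fix $\sigma_*\in(\sigma_0,1)$ and put
$$\psi:=\sigma(\sigma+1)-\tfrac1{16}(E-E_0)^2.$$
Minimize $G-\eps\psi$ over the jets with $-\frac12\leq\sigma\leq\sigma_*$ and $|E-E_0|\leq8$. At minimizers $0\leq G\leq\eps\psi\leq2\eps$. Hence they have $\sigma\geq0$ and $|E-E_0|<8$, and for small $\eps$ they lie over a fixed compact subset of the interior of the region.

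If no minimizer has $\sigma=\sigma_*$, then Lemma \ref{lem:G} applies to $u_j$ with $h=\eps\psi+c_j$, where $c_j=O(\eps)$ are constants. Here $d=1-\sigma^2+O(\eps)$, and the left hand side of \eqref{eq:G} is
$$\eps\big(k(2+\sigma)+\psi_E+O(\eps)\big)\geq\eps/2.$$
This is impossible as $\mu_j\to0$. So some minimizer has $\sigma=\sigma_*$. Letting $\eps\to0$ and then $\sigma_*\to1$, we get a jet with $\sigma=1$ and $G=0$. There $|x|=\tau$ and $ku=|x|^k$.

(c) By \eqref{eq:radial}, $|\la Du_j,x\ra|\leq|x|^k+o(1)$ locally uniformly. Hence the nonnegative function $t\mapsto|tx|^k\mp ku(tx)$ is nondecreasing, and so it vanishes for $t\leq1$. The mean value theorem for $u_j$ then produces jets over $tx$ with equality in the second inequality of \eqref{eq:radial}, and thus in (III).
\end{proof}

\begin{corollary}\label{cor:three}
If $0<r_1<r<r_2$ and $\overline B_{r_2}(y)\subset U$, then
$$P_\beta(y,r)\leq\max\{P_\beta(y,r_1),P_\beta(y,r_2)\}.$$
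\end{corollary}

\begin{proof}
Otherwise, after a normalization, we are in the second case of Lemma \ref{lem:contact}, with equality in one of (I)--(III) at some jet. By (a), (b) and (c), equality then holds in (I) at a point of the inner sphere, a contradiction.
\end{proof}

Define the order of $J$ at $y\in U$ by
$$\ord(y):=\limsup_{r\to0}\frac{\log m(y,r)}{\log r}-1\in[0,\infty].$$
By \eqref{eq:P-m}, $\liminf_{r\to0}P_\beta(y,r)=0$ if $\beta<\ord(y)$, and $\lim_{r\to0}P_\beta(y,r)=\infty$ if $\beta>\ord(y)$. Corollary \ref{cor:three} therefore gives
\begin{equation}\label{eq:monotone}
P_\beta(y,\cdot)\text{ is }
\begin{cases}
\text{nondecreasing}&\text{if }0<\beta<\ord(y),\\
\text{positive and nonincreasing near }0&\text{if }\beta>\ord(y).
\end{cases}
\end{equation}

\section{Size of the critical set}\label{sec:size}

We begin with the case of equality in Corollary \ref{cor:three}.

\begin{lemma}\label{lem:wedge}
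Let $J$ be a limit solution in $\Rn$ and $\beta>0$. Let $F$ be a compact set such that $P_\beta(y,r)=1$ for all $y\in F$ and $r>0$. Then $\cH^d(F)=0$ for every $d>n-2$.
\end{lemma}

\begin{proof}
Take a point of $F$. We may assume that it is the origin and that $u(0)=0$. Over every sphere $\partial B_r$ there is a jet with equality in one of (I)--(III). Using Lemma \ref{lem:contact} repeatedly, we find jets with $\sigma=G=0$ over points $x_i^0\to\infty$. By part (b) we also find points $x_i^\pm\to\infty$ with $\pm ku(x_i^\pm)=|x_i^\pm|^k$.

We may assume that the directions of these points converge to unit vectors $e^0$ and $e^\pm$. By part (c), $u(re^\pm)=\pm r^k/k$ for all $r>0$. Since $u(x_i^0)=0$ and $|\xi|\leq C|x|^\beta$ on $J$, the vectors $e^0$, $e^+$ and $e^-$ are distinct. So two of them are linearly independent.

Let $y\in F$. Condition (I) and \eqref{eq:radial}, both centred at $y$, give
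$$|x_i^\pm|^k\leq|x_i^\pm-y|^k+k|u(y)|\quad\text{and}\quad|x_i^0|\leq|x_i^0-y|.$$
As $k>1$, letting $i\to\infty$ yields $\la e^\pm,y\ra\leq0$ and $\la e^0,y\ra\leq0$.

We have shown that at each point of $F$, the normal cone of the convex hull of $F$ has dimension at least two. For any compact convex set in $\Rn$, the points with this property form a set of $\sigma$-finite $\cH^{n-2}$-measure. This is a theorem of Anderson and Klee, see \cite[Section 2.2]{Sch}.
\end{proof}

\begin{proposition}\label{prop:dimension}
For every limit solution, the set $\{y\in U:0<\ord(y)<\infty\}$ has Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
Fix $d>n-2$ and $M>1$. For $\beta\in[1/M,M]$, $0<\eps<1/(2M)$ and $r_0>0$, let $F=F(\beta,\eps,r_0)$ be the set of points $y$ such that $\overline B_{r_0}(y)\subset U$ and, on $(0,r_0)$,
$$P_{\beta-\eps}(y,\cdot)\text{ is nondecreasing},\qquad P_{\beta+\eps}(y,\cdot)\text{ is positive and nonincreasing}.$$
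For each $\eps$, by \eqref{eq:monotone}, countably many such sets cover $\{1/M\leq\ord\leq M\}$.

We claim that if $\eps=\eps(n,d,M)$ is small, then for all $y\in F$ and $r\leq\eps r_0$ the set $F\cap B_r(y)$ can be covered by finitely many balls $B_{r_l}(y_l)$ with $y_l\in F$ and $\sum_lr_l^d\leq r^d/2$. Iterating the claim gives $\cH^d(F)=0$, which proves the proposition.

Suppose that the claim fails for limit solutions $J_i$ and sets $F_i$, with $\eps_i\to0$ and $\beta_i\to\beta$. Denote the corresponding quantities by $P^i$. We normalize so that $y=0$, $u(0)=0$, $r=1$ and $P^i_{\beta_i}(0,1)=1$. By the continuity and scaling of $\cP_\beta$,
$$P^i_{\beta_i\pm\eps_i}(y,r)=(1+o(1))\,r^{\mp\eps_i}P^i_{\beta_i}(y,r).$$
Hence $P^i_{\beta_i}(y,r)/P^i_{\beta_i}(y,r')\to1$, uniformly for $y\in F_i$ and for $r,r'$ in compact subsets of $(0,\infty)$. In particular the sets $J_i$ are locally bounded. Along a subsequence, they converge to a limit solution $J$ in $\Rn$, and the closures of $F_i\cap B_1$ converge to a compact set $F_\infty$.

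Let $F_i\ni y_i\to y$ and $r,r'>0$. By Kuratowski convergence there are $r_i\to r$ with
$$P_\beta(y,r)\leq\liminf_{i\to\infty}P^i_{\beta_i}(y_i,r_i)\leq\limsup_{i\to\infty}P^i_{\beta_i}(y_i,r')\leq P_\beta(y,r').$$
So $P_\beta(y,\cdot)$ is constant for every $y\in F_\infty$, and $P_\beta(0,\cdot)\equiv1$. The continuity and scaling of $\cP_\beta$ also give $P_\beta(y,r)\to1$ as $r\to\infty$. Thus Lemma \ref{lem:wedge} applies, and $\cH^d(F_\infty)=0$.

Cover $F_\infty$ by finitely many open balls with $\sum r_l^d<2^{-d-1}$. For large $i$ they cover $F_i\cap B_1$. Doubling the radii of those that meet $F_i$ and moving their centres to $F_i$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinity}]
On each ball $U\subset\subset\Om$, an $\infty$-harmonic function $u$ is the limit, as $p\to\infty$, of the $p$-harmonic functions with the same boundary values \cite{BDM,Je}. So $u$ comes from a limit solution in $U$. By \cite{OAI}, $\ord(y)>0$ at every critical point $y$.

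If $\ord(y)=\infty$ and $\overline B_{2R}(y)\subset\Om$, then \eqref{eq:P-m} and \eqref{eq:monotone} give
$$m(y,r)\leq C(n)(r/R)^{1+\beta}m(y,2R)\quad\text{for all }r<R\text{ and }\beta>0.$$
Hence $u$ is constant in $B_R(y)$. The set $\{\ord=\infty\}$ is thus open and closed in $\Om$, and it is empty because $u$ is not constant. Now apply Proposition \ref{prop:dimension}.
\end{proof}

\section{Proofs of Theorems \ref{thm:local} and \ref{thm:global}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\alpha:=2+2\gamma>0$. For a ball $B=B_r(y)$ put
$$\mathcal W_u(B):=r^{n-2}\sup_{B_{4r}(y)}|Du|^\alpha.$$
Let $\mathcal S_p$ be the class of $p$-harmonic functions in $B_4$ with $u(0)=0$ and $|Du|\leq1$. We call a finite family of open balls \emph{good} for $u\in\mathcal S_p$ if the centres lie in $\overline B_1$, the radii are at most $1/2$, and the sum of $\mathcal W_u$ over the family is less than $1/2$.

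\underline{Step 1}: We find $p_0(n,\gamma)$ such that for $p\geq p_0$ and $u\in\mathcal S_p$, some good family covers the critical points of $u$ in $\overline B_1$.

Otherwise there are counterexamples $u_j$ with $p_j\to\infty$, converging to a limit solution $J$ in $B_4$. Let $Z$ be the compact set of all subsequential limits of their critical points in $\overline B_1$. Let $V(y,r)$ be the maximum of $|\xi|$ among the jets over $\overline B_{4r}(y)$. By Proposition \ref{prop:decay} and Lemma \ref{lem:Lip},
$$\ord(y)\geq\beta_0\quad\text{and}\quad V(y,r)\leq Cr^{\beta_0}\quad\text{for }y\in Z.$$
Let $M:=3/\alpha$. By Proposition \ref{prop:dimension}, the set $Z\cap\{\ord\leq M\}$ is $\cH^{n-2+\alpha\beta_0}$-null. On the rest of $Z$, which is trivially $\cH^{n+1}$-null, \eqref{eq:P-m} and \eqref{eq:monotone} give $V(y,r)\leq Cr^M$. Hence $Z$ can be covered by small open balls $B_{r_l}(y_l)$, $y_l\in Z$, with
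$$\sum_lr_l^{n-2}V(y_l,r_l)^\alpha<1/2.$$
By compactness, finitely many of them suffice. For large $j$ this family is good for $u_j$ and covers its critical points in $\overline B_1$, a contradiction.

\underline{Step 2}: Fix $p\geq p_0$. By the interior H\"older estimate for the gradient, $\mathcal S_p$ is compact in $C^1_{\loc}(B_4)$. A family given by Step 1 for $u$ remains good for nearby functions, and their gradients are bounded away from zero on the uncovered part of $\overline B_1$. Thus there is $\eta=\eta(n,p,\gamma)\in(0,1/2)$ such that every $u\in\mathcal S_p$ has a good family with $|Du|\geq\eta$ on the uncovered part of $\overline B_1$. After discarding unnecessary balls, each ball of the family contains a point where $|Du|<\eta$. By Schauder estimates, $|Du|^{2\gamma}|D^2u|^2\leq C(n,p,\gamma)$ on the uncovered part.

\underline{Step 3}: Let $u$ be $p$-harmonic in $\Om$, and let $B=B_r$ with $B_{4r}\subset\subset\Om$. Rescaling Step 2, we obtain finitely many balls $B^l$, the children of $B$, such that
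\begin{equation}\label{eq:iteration}
\sum_l\mathcal W_u(B^l)\leq\frac12\mathcal W_u(B),\qquad\int_{(B\cap\{Du\neq0\})\setminus\bigcup_lB^l}|Du|^{2\gamma}|D^2u|^2dx\leq C\mathcal W_u(B).
\end{equation}
If $\mathcal W_u(B)=0$, there are no children. We repeat the construction for each child, and so on.

A sufficiently small ball containing a given noncritical point has no children, because $|Du|$ varies by a factor less than $2$ on its fourfold enlargement. So every noncritical point of $B$ lies in one of the domains of integration. Summing \eqref{eq:iteration} over the generations gives
$$\int_{B\cap\{Du\neq0\}}|Du|^{2\gamma}|D^2u|^2dx\leq2C\mathcal W_u(B).$$
The locally Lipschitz fields $(|Du|^{1+\gamma}-t)_+Du/|Du|$, $t>0$, are therefore bounded in $W^{1,2}(B)$. They converge uniformly to $|Du|^\gamma Du$ as $t\to0$, and the theorem follows by weak lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
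We first record a consequence of Theorem \ref{thm:local}. If $U$ is $p$-harmonic near $\overline B_{10\rho}(z)$ and $DU(z)=0$, then
\begin{equation}\label{eq:critical}
\rho^{n-2}\sup_{B_{5\rho}(z)}|DU|^2\leq C(n,p)\int_{B_{10\rho}(z)}|D^2U|^2dx.
\end{equation}
To see this, let $\rho=1$ and $z=0$. By interior estimates it is enough to bound $\|DU\|_{L^2(B_{10})}$ by $C\|D^2U\|_{L^2(B_{10})}$. If this failed, a sequence of such functions would converge to a nonconstant affine function in $W^{1,2}(B_{10})$, and hence in $C^1_{\loc}$. This is incompatible with $DU(0)=0$.

By Lieberman's boundary estimate \cite{Li}, $Du$ is H\"older continuous in $\overline\Om$. For a boundary ball $B=B_r(y)$, $y\in\partial\Om$, put
$$V(B):=r^{3/4}+\sup_{\Om\cap B_{4r}(y)}|Du|,\qquad\mathcal W(B):=r^{n-2}V(B)^2.$$
We claim that there is $C$ such that every boundary ball $B$ of radius $r\leq1/C$ admits finitely many boundary balls $B^l$ of radii at most $r/2$ with
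\begin{equation}\label{eq:boundary}
\sum_l\mathcal W(B^l)\leq\frac12\mathcal W(B),\qquad\int_{(\Om\cap B)\setminus\bigcup_lB^l}|D^2u|^2dx\leq C\mathcal W(B).
\end{equation}
Iterating \eqref{eq:boundary} gives $D^2u\in L^2(\Om\cap B)$. Together with Theorem \ref{thm:local}, this proves the theorem.

Suppose that the claim fails with $C=j$ for a ball $B_{r_j}(y_j)$. Let $V_j:=V(B_{r_j}(y_j))$ and
$$U_j(x):=\frac{u(y_j+r_jx)-u(y_j)}{r_jV_j}.$$
After rotations, the rescaled domains converge in $C^{1,1}$ to $\{x_n>0\}$ within $B_4$, and $|DU_j|\leq1$ there. The boundary values of $U_j$, viewed as functions of $(x_1,\dots,x_{n-1})$, have second derivatives bounded by $Cr_j/V_j\leq Cr_j^{1/4}$. By the local form of the estimate in \cite{Li}, a subsequence of $U_j$ converges in $C^1$, up to the boundary in $B_3$, to a $p$-harmonic function $U$ with linear values on $\{x_n=0\}$.

Let $Z$ be the set of critical points of $U$ in $\overline B_1\cap\{x_n=0\}$. If $Z\neq\emptyset$, then the boundary values vanish, and $U$ extends by odd reflection to a $p$-harmonic function in $B_3$. Let $\{z_l\}$ be a maximal $\rho$-separated subset of $Z$. It has at most $C\rho^{1-n}$ points. By \eqref{eq:critical},
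$$\sum_l\rho^{n-2}\Big(\rho^{3/4}+\sup_{B_{5\rho}(z_l)}|DU|\Big)^2\leq C\rho^{1/2}+C\int_{B_2\cap\{|x_n|<10\rho\}}|D^2U|^2dx.$$
By Theorem \ref{thm:local} we can fix $\rho<1/10$ so that the right hand side is less than $1/4$. Move the centres of the balls $B_\rho(z_l)$ to the $j$th rescaled boundary and scale back. For large $j$ this gives boundary balls satisfying the first inequality in \eqref{eq:boundary}. If $Z=\emptyset$, we take no balls.

It remains to bound $D^2U_j$ in $L^2$ near the compact set $(\overline B_1\cap\{x_n\geq0\})\setminus\bigcup_lB_\rho(z_l)$. Near its points with $x_n>0$, Theorem \ref{thm:local} gives a uniform bound. Near its points with $x_n=0$, $|DU_j|$ is bounded away from zero. There $U_j$ solves the uniformly elliptic equation $\la A,D^2U_j\ra=0$ with equicontinuous coefficients, and the linear boundary estimates \cite[Theorems 9.13 and 9.15]{GT} give a uniform bound. So the second inequality in \eqref{eq:boundary} holds with a constant independent of $j$, a contradiction.
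\end{proof}

\end{document}
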